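\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\setlist{topsep=3pt,itemsep=1pt}

\title{\bfseries Exotic planes in acylindrical 3-manifolds:\\ wild examples and finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

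\begin{document}
\maketitle

\begin{abstract}
A geodesic plane $P$ in a convex cocompact hyperbolic 3-manifold $M$ is \emph{exotic} if its intersection $P^*$ with the interior $M^*$ of the convex core is nonempty and closed in $M^*$, although $P$ is not closed in $M$. Zhang found such a plane in an acylindrical manifold. He asked whether $P^*$ can have infinite area, and whether one manifold can contain infinitely many exotic planes.

We construct acylindrical manifolds with arbitrarily many exotic planes for which $P^*$ has infinite area and $\overline P$ contains a whole end, and a quasifuchsian manifold with infinitely many.

In the other direction, we prove that every convex cocompact acylindrical manifold has only finitely many exotic planes. Thus Ratner's closed-or-dense dichotomy holds in $M$ for all but finitely many planes meeting $M^*$. The proof extends Miller's measure classification and arithmeticity theorems, in dimension three, from convex cores with totally geodesic boundary to all compact acylindrical ones.
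\end{abstract}

\section{Introduction}
This paper studies how badly, and how often, Ratner's theorem can fail for geodesic planes in an acylindrical 3-manifold.

\paragraph{Planes and convex cores.}
Let $M=\Gamma\backslash\HH^3$ be an oriented, convex cocompact hyperbolic 3-manifold of infinite volume, with limit set $\Lambda$ and domain of discontinuity $\Omega$. Write $M^*$ for the interior of the convex core $\Gamma\backslash\hull(\Lambda)$. An \emph{end} of $M$ is a component of $M-M^*$. We call $M$ \emph{acylindrical} if $\Gamma\backslash(\HH^3\cup\Omega)$ has incompressible boundary and each of its essential cylinders is boundary parallel. The components of $\Omega$ are then Jordan domains with disjoint closures and diameters tending to zero.

A circle $C\subset S^2$ determines a \emph{geodesic plane} $P\subset M$, the image of $\hull(C)$. Put $P^*=P\cap M^*$. Let $\cC$ be the space of oriented circles, and $\cC^*$ the connected open set of those that separate $\Lambda$, or equivalently have $P^*\neq\emptyset$.

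In finite volume every plane is closed or dense \cite{Rat,Sha}. McMullen, Mohammadi and Oh proved the following substitute.

\begin{thm}[\cite{MMO2}]\label{thm:MMO}
Let $M$ be acylindrical and $C\in\cC^*$. Either $P$ is dense in $M$, or $P^*$ is closed in $M^*$. In the second case $\Gamma C$ is closed and discrete in $\cC^*$, and the stabilizer of $C$ is nonelementary.
\end{thm}

\paragraph{Exotic planes.}
A plane is \emph{exotic} if $P^*$ is nonempty and closed in $M^*$, while $P$ is not closed in $M$. Equivalently, $\Gamma C$ is closed in $\cC^*$ but not in $\cC$. There are no exotic planes if the core has totally geodesic boundary \cite{MMO1}. Zhang \cite{Zha} constructed one in an acylindrical manifold. In his example $P^*$ has finite area, and $P$ accumulates only on closed cylinders. He asked if $P^*$ can have infinite area. Our first theorem answers this.

\begin{thm}\label{thm:wild}
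For every $m\ge1$ there is a convex cocompact, acylindrical hyperbolic 3-manifold with $m$ distinct exotic planes $P$, each of which has the following properties:
\begin{enumerate}[label=\normalfont(\arabic*)]
\item $P^*$ has infinite area;
\item $\overline P=P\cup E$, where $E$ is a nonempty union of ends.
\end{enumerate}
\end{thm}

These planes are not dense, yet their closures have interior points.

\paragraph{The number of exotic planes.}
Zhang showed that there are at most countably many exotic planes when the boundary is incompressible, and asked if there can be infinitely many. The answer depends on the topology.

\begin{thm}\label{thm:qf}
There is a convex cocompact quasifuchsian manifold with infinitely many exotic planes satisfying {\normalfont(1)} and {\normalfont(2)}.
\end{thm}

\begin{thm}\label{thm:finite}
A convex cocompact, acylindrical hyperbolic 3-manifold $M$ has only finitely many exotic planes. More precisely, if $M^*$ contains infinitely many closed planes $P^*$, then no plane is exotic, and $\Gamma$ is contained in an arithmetic lattice.
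\end{thm}

Together with Theorem~\ref{thm:MMO}, this gives a form of Ratner's theorem in the whole manifold.

\begin{cor}
If $M$ is convex cocompact and acylindrical, then all but finitely many of the planes that meet $M^*$ are closed or dense in $M$.
\end{cor}

By Theorem~\ref{thm:wild}, the number of exceptions has no universal bound.

\paragraph{Invariant measures.}
Theorem~\ref{thm:finite} rests on a measure-theoretic counterpart of Theorem~\ref{thm:MMO}. By \emph{Haar measure} on $\cC^*$ we mean the restriction of the $\mathrm{PSL}_2(\CC)$-invariant measure on $\cC$.

\begin{thm}\label{thm:measure}
If $M$ is convex cocompact and acylindrical, then every $\Gamma$-invariant Radon measure on $\cC^*$ without atoms is a multiple of Haar measure.
\end{thm}

When the core has totally geodesic boundary, Theorem~\ref{thm:measure} and the arithmeticity statement are due to Miller \cite{Mil}, who treats all dimensions. His proof transfers measures to that boundary. Exotic planes occur only when the boundary is bent, and we use instead a reversible random walk along the planes.

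\paragraph{Questions.}
We leave two problems open.
\begin{enumerate}
\item Is the number of exotic planes in an acylindrical manifold bounded in terms of its topology?
\item Does Theorem~\ref{thm:finite} hold for geometrically finite acylindrical manifolds with cusps?
\end{enumerate}

\paragraph{Notes and references.}
The idea of closing up a quasifuchsian exotic cylinder by reflections orthogonal to it comes from \cite{Zha}, where the cylinder is credited to McMullen. Extensions of Kleinian groups by circle patterns go back to Brooks \cite{Bro}; see \cite{LZ} for acylindricity of reflection groups. Planes outside the core were classified by Torkaman and Zhang \cite{TZ}, and we use their result for property (2).

The route from equidistribution to superrigidity and arithmeticity is that of \cite{MM,BFMS,Mil}. Lemma~\ref{lm:energy} is a Margulis function argument, as in \cite{MO}. Lemma~\ref{lm:scale} adapts Babillot's use of cross-ratios \cite{Bab}. The convexity step in Proposition~\ref{prop:lebesgue} is an easy case of Ledrappier's invariance principle \cite{Led}, and Proposition~\ref{prop:holder} is an elementary relative of a theorem of De Philippis and Rindler \cite{DR}.

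Sections~\ref{sec:qf} and \ref{sec:acy} prove Theorems~\ref{thm:qf} and \ref{thm:wild}. The rest of the paper is independent of them. Section~\ref{sec:walk} introduces the walk, and Sections~\ref{sec:measure} and \ref{sec:finite} prove Theorems~\ref{thm:measure} and \ref{thm:finite}.

\section{Quasifuchsian examples}\label{sec:qf}
In this section we rotate a plane about a closed geodesic until its boundary circle touches the limit set.

Let $\Gamma_0$ be a quasifuchsian closed surface group, with limit set $\Lambda_0$ and complementary domains $\Omega_+$ (top) and $\Omega_-$ (bottom). Let $g\in\Gamma_0$ be primitive with real trace. Suppose a circle $C$ passes through $\Fix(g)$ and separates $\Lambda_0$. We call $C$ \emph{grazing} if the two arcs $I_\pm$ of $C-\Fix(g)$, and one of the open disks $D$ bounded by $C$, satisfy:
\begin{itemize}
\item $I_-\subset\Omega_-$;
\item every point of $I_+$ has a neighborhood $U$ with $U\cap D\subset\Omega_+$;
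\item $I_+\cap\Lambda_0\ne\emptyset$.
\end{itemize}
The points of $I_+\cap\Lambda_0$ are the \emph{contact points}.

\begin{prop}\label{prop:grazing}
If $C$ is grazing, then its stabilizer is $\langle g\rangle$ and $\Gamma_0C$ has an accumulation point in $\cC$. Every such point is a circle that meets $\Lambda_0$ and bounds a disk in $\Omega_+$. In particular, the plane of $C$ is exotic.
\end{prop}

\begin{proof}
Fix $o\in\HH^3$. Suppose $\gamma_nC\to C'$, where the cosets $\gamma_n\langle g\rangle$ are distinct. The points $\gamma_n^{-1}o$ stay within bounded distance of $\hull(C)$. Choose the coset representatives so that their projections to the axis of $g$ are bounded. Along a subsequence, $\gamma_n^{-1}o$ then tends to a contact point $p$. We may also assume $\gamma_no\to p'\in\Lambda_0$ and $\gamma_nD\to D'$.

Outside any neighborhood $U$ of $p$, the maps $\gamma_n$ tend uniformly to $p'$. Hence $p'\in C'$, and each point of $D'$ lies in $\gamma_n(U\cap D)$ for large $n$. Thus $D'\subset\Omega_+$. In particular $C'\ne C$. So $\langle g\rangle$ has finite index in the stabilizer of $C$, and equals it because $g$ is primitive.

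Finally, a contact point is a conical limit point. So it is a limit of orbit points $\gamma_n^{-1}o$ within bounded distance of $\hull(C)$, and these give a sequence as above.
\end{proof}

\paragraph{A family of examples.}
Let $\Sigma$ be a closed surface of genus two, and $\beta$ an essential simple closed curve on it. Fix a relatively compact open ball $B$ in Teichm\"uller space and a small $\theta>0$. For $X\in B$, let $\Gamma_X$ be obtained by bending $X$ along $\beta$ through the angle $\theta$; see \cite{EM}. This group is quasifuchsian and not Fuchsian, and the bent surface is the bottom boundary of its core. Its limit set $\Lambda_X$ is a $K$-quasicircle, where $K\to1$ as $\theta\to0$, uniformly on $B$.

Let $g$ be a primitive element represented by a loop in $\Sigma-\beta$. It stabilizes a flat piece of the bottom boundary. So we can normalize $g(z)=\lambda z$ with $\lambda>1$, with the lower half-plane contained in $\Omega_-$. Write $\Lambda_X=f(\widehat\R)$, where $f$ is $K$-quasiconformal and fixes $0$ and $\infty$. By compactness of normalized quasiconformal maps, $f(-x)/f(x)$ is uniformly close to $-1$. Hence, for $\theta$ small independently of $g$, one arc $\Lambda_1$ of $\Lambda_X-\{0,\infty\}$ has arguments in $[0,\pi/4)$, and the other has arguments in $(3\pi/4,\pi]$.

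The argument attains a maximum $\alpha$ on $\Lambda_1$, since $\Lambda_1/\langle g\rangle$ is compact. It is not constant there, since otherwise $\Lambda_X$ would be a circle. The sector $\alpha<\arg z<3\pi/4$ lies in $\Omega_+$. Therefore
$$C_g(X)=e^{i\alpha}\widehat\R$$
is grazing. It depends continuously on $X$. Let $P_g(X)$ be its plane.

Let $\mu_+(X)$ be the bending lamination of the top boundary. It is continuous in $X$ \cite{KS}. Dular and Schlenker \cite{DS} proved that a non-Fuchsian convex cocompact structure is determined by its bending lamination. The bottom lamination is always $\theta\beta$, so $X\mapsto\mu_+(X)$ is injective. By invariance of domain,
\begin{equation}\label{eq:open}
\mu_+:B\to\mathcal{ML}(\Sigma)\cong\R^6\quad\text{is an open map.}
\end{equation}

\begin{lm}\label{lm:leaf}
Every contact point of $C_g(X)$ is an endpoint of a lifted leaf of $\mu_+(X)$.
\end{lm}

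\begin{proof}
Send the contact point to $\infty$ and $D$ to the upper half-plane. Then $\Lambda_X\cap D$ is bounded and nonempty, so $\operatorname{Im}z$ attains a maximum $h>0$ on it. The half-plane $\operatorname{Im}z>h$ lies in $\Omega_+$. Its boundary meets $\Lambda_X$ in $\infty$ and a nonempty compact subset of $\CC$. The hull of this intersection is a face of the top boundary. The vertical geodesic over the rightmost finite point is an edge of that face, and hence a leaf.
\end{proof}

\begin{thm}\label{thm:generic}
For $X$ in a dense $G_\delta$ subset of $B$, every $P_g(X)^*$ has infinite area, and $\mu_+(X)$ is minimal and fills $\Sigma$.
\end{thm}

\begin{proof}
For each simple closed curve, the measured laminations that cross it form an open dense set. A lamination crossing all of them is minimal and filling. So the second property is generic by \eqref{eq:open}.

Now fix $g$. Normalize, continuously in $X$, so that $C_g(X)=\widehat\R$ and $I_+=(0,\infty)$. Put
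$$R_X=\hull(\widehat\R)\cap\Int\hull(\Lambda_X),\qquad a(X)=\operatorname{area}(R_X/\langle g\rangle).$$
A compact subset of $R_X$ lies in $R_{X'}$ for $X'$ near $X$, so $a$ is lower semicontinuous. By Baire's theorem it suffices to show that $a$ is unbounded on every nonempty open set. If not, there are $A<\infty$ and a nonempty open set $B'$ on which $A-\frac12<a\le A$.

Identify each $\Lambda_X$ with $\partial\pi_1\Sigma$, and let $Z(X)$ be the set of contact points modulo $g$. It is a nonempty compact subset of a fixed circle, and is upper semicontinuous in $X$. The region $R_X$ contains the interior of every ideal polygon with vertices in $\widehat\R\cap\Lambda_X$. Hence $\pi\cdot\#Z(X)\le a(X)$, and $Z(X)$ is finite on $B'$.

Contact points cannot collide in $B'$. Indeed, suppose $X_n\to X\in B'$, and contact points $p_n\ne p_n'$ of $X_n$ both tend to $p\in I_+$. The disk inscribed in the ideal triangle $(p_n,p_n',\infty)$ lies in $R_{X_n}$, has area $2\pi(2/\sqrt3-1)>\frac12$, and tends to the ideal point $p$. Therefore $\liminf a(X_n)\ge a(X)+\frac12>A$, which is impossible.

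Choose $X_0\in B'$ minimizing $\#Z$. For $X$ near $X_0$, at most one point of $Z(X)$ lies near each point of $Z(X_0)$, and by minimality exactly one does. So on a small ball $B''$ there is a continuous choice of contact point $\zeta:B''\to\partial\pi_1\Sigma$.

A closed geodesic asymptotic to a leaf of a lamination is itself a leaf. By Lemma~\ref{lm:leaf}, $\zeta$ therefore avoids the endpoints of lifts of nonsimple closed geodesics. These endpoints are dense, so $\zeta$ is constant. But weighted simple closed curves are dense in $\mathcal{ML}(\Sigma)$, so by \eqref{eq:open} the set $\mu_+(B'')$ contains two of them with different supports. Their lifts have no common endpoint, contradicting Lemma~\ref{lm:leaf}.
\end{proof}

We describe the closures using the following result.

\begin{thm}[{\cite[Thm.~1.4]{TZ}}]\label{thm:TZ}
Let $E$ be an end of a convex cocompact quasifuchsian manifold whose bending lamination is minimal and has no atoms. Every plane in $E$ whose boundary circle meets the limit set is dense in $E$.
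\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:qf}]
Take $X$ as in Theorem~\ref{thm:generic}. By Proposition~\ref{prop:grazing}, the planes $P_g(X)$ are exotic, and nonconjugate subgroups $\langle g\rangle$ give distinct planes. There are infinitely many of these. The same proposition and Theorem~\ref{thm:TZ} show that the closure of each plane is its union with the top end.
\end{proof}

\section{Acylindrical examples}\label{sec:acy}
In this section we transplant grazing circles into an acylindrical manifold. Theorem~\ref{thm:generic} gives only a $G_\delta$ set of parameters, so the quasifuchsian group must not be perturbed.

Fix $\Gamma_0$ and grazing circles $C_1,\dots,C_m$ in distinct orbits.

\begin{lm}\label{lm:ladder}
There are a $\Gamma_0$-invariant trivalent graph $L\subset\Omega_-$ without triangles, and an invariant, locally finite family of closed round disks in $\Omega_-$ indexed by its vertices, such that:
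\begin{enumerate}[label=\normalfont(\alph*)]
\item adjacent disks meet with exterior angle $\pi/4$, and other pairs are disjoint;
\item each face of $L$ is bounded by a cycle without chords, and two faces share at most one edge;
\item the complement of the open disks is a disjoint union of compact polygons, or \emph{holes}, one in each face, with a side for each vertex of that face;
\item each disk is orthogonal to, or disjoint from, each circle of $\bigcup_j\Gamma_0C_j$.
\end{enumerate}
\end{lm}

\begin{proof}
Give $Y=\Gamma_0\backslash\Omega_-$ its hyperbolic metric. The arcs $I_-$ project to a finite union $c$ of closed curves with finitely many multiple points. Take the graph dual to a simplicial triangulation of $Y$. After an isotopy, its edges are smooth and meet at angles $2\pi/3$, and it meets $c$ orthogonally, at finitely many points that are neither vertices nor multiple points.

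Let $\epsilon$ be small. Replace each vertex by a regular hexagon of side $\epsilon$, with alternate sides perpendicular to the three edges. Replace each edge by a ladder joining two such sides, with rungs of length $\epsilon$ spaced $(1+o(1))\epsilon$ apart. Arrange that at each crossing with $c$ one rung, called \emph{special}, lies along $c$. The lift $L$ of the resulting graph is trivalent. Its faces are squares, hexagons, and pairwise disjoint large faces, and (b) holds.

Put a disk of radius $(1+o(1))r\epsilon$ at each vertex, where $r=1/(2\cos\frac\pi8)<0.55$. After rescaling by $1/\epsilon$, the picture is everywhere within $o(1)$ of a Euclidean model made of unit squares and hexagons. In the model, adjacent disks meet at angle $\pi/4$, and other centers are at least $\sqrt2>2r$ apart. Centers not on a special rung have distance at least $1>r$ from $c$. So (c) and all the disjointness requirements hold, and they persist when the disks move by $o(\epsilon)$.

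It remains to make the angles exact. First move the two disks of each special rung so that they are orthogonal to $c$ and meet at angle $\pi/4$. Color the other vertices of $\Gamma_0\backslash L$ with four colors, adjacent vertices receiving different colors. One color at a time, move each disk so that it meets its three current neighbors at angle $\pi/4$. In a rescaled M\"obius chart, the equations for its center $x$ and radius $\varrho$ are
$$|x-x_j|^2=\varrho^2+\varrho_j^2+\sqrt2\,\varrho\varrho_j,\qquad j=1,2,3.$$
In the model their Jacobian is invertible, because the three centers $x_j$ are not collinear. So each move has size $o(\epsilon)$. Every nonspecial edge gets the correct angle when the later of its two endpoints is moved.
\end{proof}

\paragraph{The reflection group.}
Remove from $\HH^3$ the open half-spaces over the disks. What remains is a convex polyhedron $\Pi$ with dihedral angles $\pi/4$, whose interior contains $\hull(\Lambda_0)$. By Poincar\'e's theorem, the reflections in its faces generate a discrete Coxeter group $W$ with fundamental domain $\Pi$. Put $\widehat\Gamma=W\rtimes\Gamma_0$.

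Let $\Pi_\infty$ be the union of $\Omega_+$ and the holes. Each of its points has a neighborhood covered by finitely many $W$-translates of $\Pi\cup\Pi_\infty$. So $W\Pi_\infty$ is an open subset of the domain of discontinuity $\Omega$ of $\widehat\Gamma$. Also $\Gamma_0\backslash(\Pi\cup\Pi_\infty)$ is compact. Its image in the connected space $\widehat\Gamma\backslash(\HH^3\cup\Omega)$ is thus open and closed. It follows that $\widehat\Gamma$ is convex cocompact and $\Omega=W\Pi_\infty$.

For a hole $H$, let $W_H$ be generated by the reflections in its sides. The components of $\Omega$ are the translates of $\Omega_+$, whose stabilizer is $\Gamma_0$, and of the sets $W_HH$, whose stabilizers are the $W_H$. By Selberg's lemma, choose a torsion-free, orientation preserving subgroup $\Gamma\subset\widehat\Gamma$ of finite index.

\begin{prop}\label{prop:acy}
The manifold $M=\Gamma\backslash\HH^3$ is acylindrical.
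\end{prop}

\begin{proof}
Faces of $L$ have no chords, so $W_H$ is the Coxeter group of a polygon with angles $\pi/4$, and $W_HH$ is a disk. Hence the boundary is incompressible. A cylinder that is not boundary parallel would give an element of infinite order stabilizing two components of $\Omega$. We show there is none.

Conjugates of $\Gamma_0$ meet $W$ trivially. For $1\ne w\in W$, the set $w\overline{\Omega_+}$ lies in one of the disks and so misses $\overline{\Omega_+}$. It remains to treat an infinite group $W_H\cap wW_{H'}w^{-1}$. We may take $w$ shortest in $W_HwW_{H'}$, and must show $H=H'$ and $w=1$.

We use two standard facts \cite[Ch.~2]{AB}. First, the intersection is generated by those generators $s$ of $W_H$ for which $w^{-1}sw$ is a generator of $W_{H'}$. Second, if an element has reduced words beginning with $s$ and with $t$, then $\langle s,t\rangle$ is finite, and the element has a reduced word beginning with the longest element of $\langle s,t\rangle$.

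Since $L$ has no triangles, the first fact gives two such generators $s,s'$ that are not adjacent. The finite Coxeter labels are even, so distinct generators are not conjugate. Thus $w$ commutes with $s$ and $s'$, and $H=H'$ by (b). Suppose a reduced word for $w$ begins with $t$. Then $t\ne s$, and $sw=ws$ is longer than $w$. So $sw$ has reduced words beginning with $s$ and with $t$, and hence one beginning with $stst$. Therefore $tw$ has a reduced word beginning with $s$. The same holds for $s'$. So $\langle s,s'\rangle$ is finite, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Apply the construction to a group $\Gamma_0=\Gamma_X$ from Theorem~\ref{thm:generic} and $m$ of its circles $C_g(X)$ in distinct orbits. Let $C$ be one of them. Let $W_C$ be generated by the reflections in the faces of $\Pi$ whose planes meet $\hull(C)$. By (d), $W_C$ preserves $C$, and $\hull(C)=W_C(\hull(C)\cap\Pi)$. We claim that, for $\gamma\in\widehat\Gamma$,
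\begin{equation}\label{eq:tile}
\gamma\hull(C)\cap\Pi\neq\emptyset\quad\Longrightarrow\quad\gamma C\in\Gamma_0C.
\end{equation}
Indeed, after multiplying $\gamma$ on the right by an element of $W_C$, we have $\gamma x\in\Pi$ for some $x\in\hull(C)\cap\Pi$. Write $\gamma=\gamma_0w$ with $\gamma_0\in\Gamma_0$ and $w\in W$. Then $w$ is a product of reflections in faces through $x$, so $w\in W_C$.

By \eqref{eq:tile}, the $m$ circles give distinct planes in $M$. Since the tiling by copies of $\Pi$ is locally finite, \eqref{eq:tile} also shows that every accumulation point of $\Gamma C$ is a $\widehat\Gamma$-translate of an accumulation point of $\Gamma_0C$. At least one exists, because $\Gamma\cap\Gamma_0$ has finite index in $\Gamma_0$. By Proposition~\ref{prop:grazing}, each of them meets the limit set and bounds a disk in a translate of $\Omega_+$. Thus the plane $P$ of $C$ is exotic.

The ends belonging to these translates are finite covers of the top end of $\Gamma_0\backslash\HH^3$. Their bending laminations again have ideal polygons as complementary regions, and so are minimal without atoms. Theorem~\ref{thm:TZ} now gives (2). Finally, $R_X\subset\Int\Pi$, and only elements of $\Gamma_0$ can identify two points of $\Int\Pi$. So $R_X/\langle g\rangle$ embeds in the quotient of $\hull(C)$ by its stabilizer in $\widehat\Gamma$. This gives (1).
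\end{proof}

\section{Random walks along planes}\label{sec:walk}
From now on, $M=\Gamma\backslash\HH^3$ is any convex cocompact acylindrical manifold of infinite volume. In this section we build a random walk that follows a plane while staying in a compact part of $\cC^*$.

\paragraph{The linear model.}
Let $V$ be the space of Hermitian $2\times2$ matrices, with the form $\ip xx=-\det x$ and the action $x\mapsto\gamma x\gamma^*$. We identify $\cC$ with $\{v:\ip vv=1\}$. Fix $o\in\HH^3\subset V$, and let $|\cdot|$ be the associated Euclidean norm. We identify $S^2$ with the future null vectors of norm one. The circle of $v$ is $C_v=S^2\cap v^\perp$. For $\xi\in C_v$, the circles $v+t\xi$, $t\in\R$, form the \emph{pencil} tangent to $C_v$ at $\xi$.

Put $|\gamma|=d(o,\gamma o)$. Then $\gamma$ has operator norm $e^{|\gamma|}$, and
\begin{equation}\label{eq:busemann}
|\gamma^{-1}\xi|=\frac{\ip\xi{\gamma o}}{\ip\xi o}=e^{|\gamma|-2(\gamma o\mid\xi)},
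\end{equation}
where $(\cdot\mid\cdot)$ is the Gromov product at $o$. Angles are measured at $o$ unless we say otherwise.

Acylindricity enters the construction through the next lemma; compare \cite[Appendix]{Zha}.

\begin{lm}\label{lm:branch}
There is a relatively compact open set $U_0\subset\cC^*$ with the following property. For each compact $T\subset\cC^*$ there is $\delta>0$ such that, for all $v\in T$, the set $\{\gamma o:\gamma^{-1}v\in U_0\}$ has three accumulation points at mutual angles greater than $\delta$.
\end{lm}

\begin{proof}
The lifted ends correspond to the components $\Omega_j$ of $\Omega$. They lie at mutual distances greater than some $2\epsilon>0$. The complement of their open $\epsilon$-neighborhoods is $\Gamma Q$, for a compact $Q\subset\Int\hull(\Lambda)$. Let $U_0$ contain the circles of all planes that meet $Q$.

Let $A(v)\subset C_v$ be the accumulation set in the statement. A point of $C_v-A(v)$ has a half-plane neighborhood in $\hull(C_v)$ that misses $\Gamma Q$, and hence lies within $\epsilon$ of one lifted end. Since the sets $\overline{\Omega_j}$ are disjoint, each component of $C_v-A(v)$ lies in a single $\overline{\Omega_j}$.

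If the lemma fails, there are $v_n\to v\in T$ with $A(v_n)$ covered by two balls of radius $1/n$. Only finitely many $\Omega_j$ exceed any given diameter. Passing to the limit, we find that $C_v$ is covered by two of the $\overline{\Omega_j}$, and so by one. The complement of this $\overline{\Omega_j}$ is connected, misses $C_v$, and contains $\Lambda$ in its closure. Thus $C_v$ does not separate $\Lambda$, a contradiction.
\end{proof}

In particular $\Gamma U_0=\cC^*$. Choose a smooth function $\psi:\cC\to[0,1]$, equal to $1$ on $U_0$, such that $U=\{\psi>0\}$ is connected and $T=\overline U$ is a compact subset of $\cC^*$.

\paragraph{Trees.}
Given $R$, compactness provides a finite symmetric set $S_0\subset\Gamma$, containing $1$, with the following property. For each $v\in T$ there are three elements $s\in S_0$ with $s^{-1}v\in U_0$ and $|s|\ge R$, whose directions make mutual angles greater than $\delta$.

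Fix $v\in T$ and $\zeta\in S^2$. If $\gamma^{-1}v\in T$, then two of the three corresponding points $\gamma so$, seen from $\gamma o$, make an angle at least $\delta/2$ with $\zeta$. Call these two elements $\gamma s$ the \emph{children} of $\gamma$. Work in the upper half-space with $\zeta=\infty$, and let $\gamma o$ have height $h$. The children have height $O(e^{-R}h)$ and horizontal displacement $O(h)$, and their horizontal separation is at least a fixed multiple of $h$. The constants depend only on $\delta$.

Fix $R$ large. Then the $2^m$ descendants of $\gamma$ in generation $m$ are distinct, and $\gamma o$ is within bounded distance of a vertical segment of length $O(m)$ above each of them. So an element has $O(m)$ ancestors $m$ generations back. Fix $m$ so that this number is at most $2^{m-2}$.

\paragraph{The walk.}
Let $S\supset S_0^m$ be finite and symmetric, and put
$$\ell=\max_{s\in S}|s|,\qquad \Psi(v)=\sum_{s\in S}\psi(s^{-1}v),\qquad q=\psi/\Psi.$$
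On $T$ we have $1\le\Psi\le\#S$. Extended by zero, $q$ is smooth. Note that $U_0$ and $S$ can be taken as large as we please.

From $v\in T$, the walk chooses $s\in S$ with probability $\psi(s^{-1}v)/\Psi(v)$ and moves to $s^{-1}v$. A path is $\omega=(v,\bs)$ with $\bs=(s_1,s_2,\dots)$. We write
$$\gamma_n=s_1\cdots s_n,\qquad v_n=\gamma_n^{-1}v,\qquad \Theta\omega=(v_1,(s_2,s_3,\dots)).$$
Probability and expectation are denoted by $\bP_v$ and $\bE_v$. The transition probabilities are Lipschitz, so
\begin{equation}\label{eq:couple}
\text{the laws of $(s_1,\dots,s_n)$ under $\bP_v$ and $\bP_{v'}$ differ by }O(e^{\ell n}|v-v'|)
\end{equation}
in total variation. Summing over the last step also gives
\begin{equation}\label{eq:q}
\bE_v[1/q(v_n)]\le(\#S)^2\qquad(n\ge1).
\end{equation}
Below, $c>0$ may change from line to line, and all estimates are uniform in $v\in T$.

\begin{lm}\label{lm:walk}
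\begin{enumerate}[label=\normalfont(\arabic*)]
\item Almost surely $\gamma_no$ tends to a point $\xi\in C_v$. Put $\xi_n=\gamma_n^{-1}\xi\in V$. With probability $1-O(e^{-cn})$, both $|\xi_n|$ and the angle between $\gamma_no$ and $\xi$ are $O(e^{-cn})$.
\item The law of $\xi$ is weakly continuous in $v$ and has no atoms.
\item There is $\alpha>0$ such that $\bE_v|\gamma_n^{-1}w|^{-\alpha}=O(e^{-cn}|w|^{-\alpha})$ for all nonzero $w\in v^\perp$.
\end{enumerate}
\end{lm}

\begin{proof}
Write $\psi_x=\psi(x^{-1}v)$. The process $\gamma_n$ is a reversible chain on $\{x\in\Gamma:\psi_x>0\}$, with conductances $\psi_x\psi_y$ for $x^{-1}y\in S$ and vertex weights comparable to $\psi_x$. Let $N(x)$ be the set of descendants of $x$ in generation $m$. They have $\psi_y=1$. So for finitely supported $f$,
$$2^m\sum_x\psi_xf(x)^2\le2\sum_x\sum_{y\in N(x)}\psi_x\psi_y\,(f(x)-f(y))^2+2^{m-1}\sum_y\psi_yf(y)^2.$$
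Thus the Dirichlet form dominates a fixed multiple of the squared norm. The transition operator has nonnegative entries, so its norm is at most some $\varrho<1$. Splitting off the first step, we get
$$\bP_v(\gamma_{n+1}=y)=O\Big(\sum_{s\in S}\psi_s^{1/2}\varrho^n\Big)=O(\varrho^n).$$

A ball of radius $r$ contains $O(e^{2r})$ orbit points. Hence $\bP_v(d(z,\gamma_no)\le cn)=O(e^{-cn})$, uniformly in $z\in\HH^3$. The steps are bounded, so $\gamma_no$ converges. It stays near $\hull(C_v)$, so the limit is in $C_v$.

If $d(o,z)=L$, then also $d(z,\gamma_no)\ge L-\ell n$. So with probability $1-O(e^{-cL})$ we have $d(z,\gamma_no)\ge c(L+n)$ for all $n$. Adding the angles subtended by the steps, we obtain:
\begin{quote}
$(*)$ With probability $1-O(e^{-cL})$, the angle at $z$ between $o$ and $\xi$ is $O(e^{-cL})$.
\end{quote}
Apply $(*)$ to the walk after time $n$, with $z\in[o,\gamma_no]$ at distance $|\gamma_n|/4$ from $\gamma_no$. With probability $1-O(e^{-cn})$ we get $|\gamma_n|\ge cn$ and $(\gamma_no\mid\xi)\ge\frac34|\gamma_n|-O(1)$. Now (1) follows from \eqref{eq:busemann}.

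Continuity in (2) follows from (1) and \eqref{eq:couple}. So $\bP_v(\xi=\zeta)$ is upper semicontinuous on $T\times S^2$, and attains its maximum $a$ at some $(v,\zeta)$. By the Markov property, the walk started at any descendant of $1$ also tends to $\zeta$ with probability $a$. These descendants go to infinity at a definite angle from $\zeta$. So $(*)$, applied with the viewpoint at $o$, gives $a=0$.

For (3), note that $\ip w\cdot$ has at most two zeros on $C_v$. By (2) and compactness, $\bP_v(|\ip w\xi|\le\epsilon|w|)\to0$ as $\epsilon\to0$, uniformly in $v$ and $w$. Also $|\ip w\xi|\le|\gamma_n^{-1}w|\,|\xi_n|$. So by (1), the variable $X_n=\log(|\gamma_n^{-1}w|/|w|)$ exceeds $cn$ with probability tending uniformly to $1$. Since $|X_n|\le\ell n$, there is a fixed $n$ with $\bE_vX_n\ge1$. Then $\bE_ve^{-\alpha X_n}\le1-\alpha/2$ for small $\alpha$, and iteration gives (3).
\end{proof}

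\paragraph{Reversible measures.}
Given a probability measure $\nu$ on $U$, put $\bP=\int\bP_v\,d\nu(v)$. We call $\nu$ \emph{reversible} if $(v_0,s_1)$ and $(v_1,s_1^{-1})$ have the same law. Then $\Theta$ preserves $\bP$. As for any stationary Markov chain, invariant events depend only on $v_0$. So normalized restrictions of $\nu$ to invariant sets are reversible, and so are its ergodic components.

Let $\mu$ be a $\Gamma$-invariant Radon measure on $\cC^*$, \emph{normalized} so that $\int\psi\Psi\,d\mu=1$. Then $\nu=\psi\Psi\mu$ is reversible. Since $\mu(U_0)\le1$ and $\Gamma U_0=\cC^*$, normalized measures are uniformly bounded on each compact subset of $\cC^*$.

Put $\Delta(v,v')=v'-\ip v{v'}v$. This vector lies in $v^\perp$, is equivariant, and vanishes only for $v'=\pm v$.

\begin{lm}\label{lm:energy}
For $\nu=\psi\Psi\mu$ as above, $\iint_{v'\ne\pm v}|\Delta(v,v')|^{-\alpha}\,d\nu\,d\nu$ is bounded independently of $\mu$.
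\end{lm}

\begin{proof}
For small $\epsilon$, the $v'\in\cC$ with $|\Delta(v,v')|\le\epsilon$ for some $v\in T$ form a compact set $T'\subset\cC^*$. Let $u=|\Delta|^{-\alpha}$ where $0<|\Delta|\le\epsilon$, and $u=0$ elsewhere. Fix $n$ so that the bound in Lemma~\ref{lm:walk}(3) is at most $\frac12|w|^{-\alpha}$. By stationarity of $\nu$ and invariance of $\mu$,
$$\iint\min(u,N)\,d\nu\,d\mu=\iint\bE_v\min\big(u(v_n,\gamma_n^{-1}v'),N\big)\,d\nu(v)\,d\mu(v').$$
On the right, pairs with $|\Delta(v,v')|\le\epsilon$ contribute at most $\iint\min(u/2,N)$, by Jensen's inequality. The other pairs contribute at most $(\epsilon e^{-\ell n})^{-\alpha}\mu(T')$. Hence $\iint_{u\le N}u\,d\nu\,d\mu=O(1)$. Let $N\to\infty$.
\end{proof}

The next lemma takes the place of ergodicity of the horocycle flow. We think of $(\omega,r)$ as a path together with the null vector $r\xi$.

\begin{lm}\label{lm:scale}
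Let $\nu$ be reversible. Let $f(\omega,r)$, $r>0$, be a measurable map to a countably separated space, with $f(\Theta\omega,r|\xi_1|)=f(\omega,r)$. Then almost surely $f(\omega,\cdot)$ is essentially constant. If $\nu$ is ergodic, the constant does not depend on $\omega$.
\end{lm}

\begin{proof}
We may assume that $\nu$ is ergodic and $0\le f\le1$. By reversibility, a stationary two-sided path consists of two independent walks from $v_0$, the future and the past. Their limits $\xi$ and $\eta$ are distinct, by Lemma~\ref{lm:walk}(2). So $|\xi_n|\to0$ as $n\to\infty$, and $|\xi_n|\to\infty$ as $n\to-\infty$. The map $(\omega,r)\mapsto(\Theta\omega,r|\xi_1|)$ preserves $\bP\times dr/r$ and has the fundamental domain
$$Y=\{(\omega,r):r\le1<r|\xi_n|\text{ for all }n<0\}.$$
On $Y$ we have $r>e^{-\ell}$, so $Y$ has finite measure, which we normalize to $1$. Multiplying $r$ by $e^{-u}$ defines an ergodic flow $a_u$ on the quotient $Y$. We must show that $d(b)=\int_Y|f-f\circ a_b|$ vanishes for every $b$. Its zeros form a closed subgroup of $\R$.

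Consider the flow-invariant pseudometric
$$D(y,y')=\limsup_{L\to\infty}\frac1L\int_0^L|f(a_uy)-f(a_uy')|\,du.$$
By Lusin's theorem there are compact subsets of $Y$, of measure arbitrarily near $1$, on which $f$ is continuous and the inequalities defining $Y$ hold with a definite margin. Birkhoff's theorem, applied to these sets, gives the following for points whose paths lie outside a fixed null set.
\begin{enumerate}[label=(\roman*)]
\item $D(y,a_by)\to0$ as $b\to0$. Hence the identity $D(y,a_by)=d(b)$, which Birkhoff's theorem gives for rational $b$, holds for all $b$.
\item $D(y,y')=0$ if $y$ and $y'$ have the same $v_0$ and the same past, and $r\ip\xi\eta=r'\ip{\xi'}\eta$. Indeed, by \eqref{eq:busemann} the ratio of $r|\xi_n|$ to $r'|\xi_n'|$ tends to $1$ as $n\to-\infty$. So $a_uy$ and $a_uy'$ are close whenever $u$ is large and both lie in one of the compact sets.
\end{enumerate}
Clearly also $D(y,y')=0$ if $y$ and $y'$ differ only in their pasts.

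Now run four independent walks from $v_0$: two futures with limits $\xi,\xi'$, and two pasts with limits $\eta,\eta'$. Change the future as in (ii), then the past, then the future back, then the past back. We arrive at $a_by$, where
$$e^{-b}=\frac{\ip\xi\eta\ip{\xi'}{\eta'}}{\ip{\xi'}\eta\ip\xi{\eta'}}.$$
Thus $d(b)=D(y,a_by)=0$ almost surely. The right side of the display is a squared cross-ratio on $C_{v_0}$, so the law of $b$ has no atoms. The zero set of $d$ is therefore uncountable, and equals $\R$.
\end{proof}

\section{Invariant measures}\label{sec:measure}
In this section we prove Theorem~\ref{thm:measure}. We first find the conditional measures along pencils. They give a differential equation, which forces the measure to have a continuous density.

Let $\nu$ be reversible and of \emph{finite energy}, meaning $\iint|\Delta|^{-\alpha}\,d\nu\,d\nu<\infty$.

\paragraph{Measures on pencils.}
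The limit $\xi$ depends only on $\bs$. Let $\vartheta$ be the class of $v$ in $\xi^\perp/\R\xi$. It is a point of the unit circle in this Euclidean plane. The paths sharing the data $(\bs,\vartheta)$ with $\omega$ have the form $\omega^t=(v+t\xi,\bs)$. Conditioning $\bP$ on $(\bs,\vartheta)$ thus gives a measure $m_0$ in the variable $t$. Let $m_n$ be the corresponding measure for $\Theta^n\omega$, in the parametrization $v_n+t\xi_n$. Put
$$J_n(t)=\psi(v_n+t\xi_n)\prod_{j>n}\frac{q(v_j+t\xi_j)}{q(v_j)}.$$
By Lemma~\ref{lm:walk}(1), \eqref{eq:q} and Borel--Cantelli, $\sum_j|\xi_j|/q(v_j)<\infty$ almost surely. So each $J_n$ is $C^1$, and on any bounded interval $J_n>0$ for all large $n$.

\begin{prop}\label{prop:lebesgue}
Almost surely, $m_n$ is proportional to $J_n(t)\,dt$ for every $n$.
\end{prop}

\begin{proof}
By reversibility, the conditional probability of $(s_1,\dots,s_n)$ given $\Theta^n\omega$ is $\prod_{j=1}^n\psi(v_{j-1})/\Psi(v_j)$. Let $R_n(t)$ be its value at $\omega^t$. Then $m_0\propto R_nm_n$ and $J_0\propto R_nJ_n$, and similarly for any two indices. So on a bounded interval the measures $m_n/J_n$ agree up to scale for all large $n$. They define a Radon measure $\mathfrak m_\omega$ on $\R$, up to scale, with $m_n\propto J_n\mathfrak m_\omega$.

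The measure $\mathfrak m_{\Theta\omega}$ is the image of $\mathfrak m_\omega$ under $t\mapsto|\xi_1|t$. Apply Lemma~\ref{lm:scale} to the image of $\mathfrak m_\omega$ under $t\mapsto t/r$. It shows that almost surely $\mathfrak m_\omega$ is invariant, up to scale, under all dilations about $0$. The same then holds about $m_0$-almost every $t$. Dilations about two points generate the group of increasing affine maps, and translations are commutators in this group. So either $\mathfrak m_\omega$ is Lebesgue measure, or $m_0$ is a point mass.

The first alternative is an invariant event. If it fails with positive probability, restrict $\nu$ to its complement. We may then assume that $v$ is almost surely a function of $(\bs,\vartheta)$. We obtain a contradiction by estimating the mutual information
$$I_n=I(v_0;s_1,\dots,s_n)=H(s_1,\dots,s_n)-nH(s_1\mid v_0)$$
in two ways.

Write $\bs'=(s_2,s_3,\dots)$ and $\vartheta'=\vartheta(\Theta\omega)$. Let $\kappa_\bs$ be the law of $\vartheta$ given $\bs$. Then $\kappa_{\bs'}=\bE[(s_1^{-1})_*\kappa_\bs\mid\bs']$, and $s_1^{-1}$ is an isometry between the two circles. The functional $\sum_k2^{-|k|}|\hat\kappa(k)|^2$ is strictly convex and invariant under isometries. Stationarity forces equality in Jensen's inequality, so $(s_1^{-1})_*\kappa_\bs=\kappa_{\bs'}$. This says that $s_1$ and $\vartheta'$ are independent given $\bs'$. The entropy of the process $\bs$ is therefore
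$$H(s_1\mid\bs')=H(s_1\mid\bs',\vartheta')=H(s_1\mid\bs',v_1)=H(s_1\mid v_1)=H(s_1\mid v_0).$$
The last two steps use the Markov property and reversibility. Hence $I_n=o(n)$.

On the other hand, given $s_1,\dots,s_n$ we know that $v_0\in\gamma_nT$. So
$$I_n\ge-\bE\log\nu(\gamma_nT)\ge-\log\bE\,\nu(\gamma_nT).$$
If $v'\in\gamma_nT$, then $|\gamma_n^{-1}\Delta(v_0,v')|=O(1)$. By Lemma~\ref{lm:walk}(3), Markov's inequality and finite energy, $\bE\,\nu(\gamma_nT)=O(e^{-cn})$. Thus $I_n\ge cn-O(1)$, a contradiction.
\end{proof}

A measurable map $F$ from $U$ to a metric space is \emph{$L$-Lipschitz along pencils} if almost surely $d(F(v),F(v+t\xi))\le L|t|$ for $m_0$-almost every $t$. The Lipschitz inequality then holds for almost every pair of points on almost every pencil.

\begin{prop}\label{prop:holder}
If $F:U\to[1,2]$ is $L$-Lipschitz along pencils, then $F\nu$ has a locally H\"older density, with local bounds depending on $F$ only through $L$. In particular $\nu$ has a continuous density.
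\end{prop}

\begin{proof}
Put $Z=\sum_{j\ge0}|\xi_j|\ge1$, a function of $\bs$, and
$$A(v)=\bE_v[Z^{-1}\,\xi\otimes\xi].$$
This tensor is positive definite on the tangent space $v^\perp$, because the law of $\xi$ has no atoms.

We check that $A$ is H\"older. If $|v-v'|\le e^{-2\ell n}$, then \eqref{eq:couple} and Lemma~\ref{lm:walk}(1) give a coupling of the two walks with $|\xi-\xi'|=O(e^{-cn})$, outside probability $O(e^{-cn})$. The terms of $Z$ and $Z'$ with $j\le cn/2\ell$ then differ by $O(e^{-cn/2})$ in total. By Lemma~\ref{lm:walk}(1), the remaining terms have exponentially small sum, outside exponentially small probability. So $|A(v)-A(v')|$ is exponentially small in $n$, as required.

Let $\varphi\in C_c^\infty(U)$. On almost every pencil, the function $t\mapsto(\varphi F)(v+t\xi)J_0(t)$ agrees almost everywhere with a compactly supported Lipschitz function, whose derivative has integral zero. Multiply by $\xi/Z$, which is constant on the pencil, and average using Proposition~\ref{prop:lebesgue}. With $\sigma=F\nu$, we get
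\begin{equation}\label{eq:pde}
\int(A\,d\varphi+b\,\varphi)\,d\sigma=0,\qquad b(v)=\bE_v\Big[\frac\xi Z\,\frac d{dt}\Big|_{t=0}\log(FJ_0)\Big].
\end{equation}
To justify the averaging we bound $b$ absolutely. A smooth nonnegative function of compact support satisfies $|dq|=O(q^{1/2})$. So, locally uniformly on $U$, the integrand defining $b$ is
$$O\Big(1+L+\sum_{j\ge1}\min(1,|\xi_j|)\,q(v_j)^{-1/2}\Big).$$
Its expectation is bounded, by Cauchy--Schwarz, \eqref{eq:q} and Lemma~\ref{lm:walk}(1).

Now work in a chart, and let $\beta$ be the H\"older exponent of $A$. For a smooth function $G$ supported in the unit ball of $\R^3$, put $G_\epsilon(x)=\epsilon^{-3}G(x/\epsilon)$. Test \eqref{eq:pde} against $G_\epsilon(x-\cdot)$, and replace $A$ by its value at $x$, which has a bounded left inverse. This gives
\begin{equation}\label{eq:grad}
|\nabla(G_\epsilon*\sigma)(x)|=O\big(\epsilon^{\beta-4}\sigma(B(x,\epsilon))\big).
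\end{equation}
Take $G\ge0$ of integral one, positive on the closed ball of radius $\frac12$, and put $u_\epsilon=G_\epsilon*\sigma$. We have $\partial_\epsilon G_\epsilon=-\sum_i\partial_i(x_iG)_\epsilon$. Applying \eqref{eq:grad} to the functions $x_iG$ gives
$$|\partial_\epsilon u_\epsilon(x)|=O\big(\epsilon^{\beta-1}u_{2\epsilon}(x)\big).$$
For a small fixed $\epsilon_0$, the quantity $u^*(\epsilon)=\sup_{\epsilon\le\epsilon'\le2\epsilon_0}u_{\epsilon'}(x)$ therefore satisfies $u^*(\epsilon)\le u^*(\epsilon_0)+\frac12u^*(\epsilon)$. So $u_\epsilon$ is bounded. It follows that $u_\epsilon$ converges uniformly with error $O(\epsilon^\beta)$, and $|\nabla u_\epsilon|=O(\epsilon^{\beta-1})$. The limit is a H\"older density for $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Let $\nu_0$ be the reversible measure given by Haar measure. Its restriction to any invariant set of positive measure has finite energy, and hence a continuous density. Since $U$ is connected, that set is conull. So $\nu_0$ is ergodic.

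Let $\mu$ be normalized, invariant and without atoms. By Lemma~\ref{lm:energy}, $\nu=\psi\Psi\mu$ has finite energy. So $\nu$ is stationary and absolutely continuous with respect to $\nu_0$, and hence equals $\nu_0$. As $\Gamma U=\cC^*$, the measure $\mu$ is Haar measure.
\end{proof}

It follows that $\Gamma$ acts ergodically on $\cC^*$ for Haar measure. From now on we take $\nu=\nu_0$.

\begin{cor}\label{cor:cont}
Let $g$ be a measurable map from $U$ to a complete separable metric space. If $g$ is $L$-Lipschitz along pencils, then it agrees almost everywhere with a continuous map. If $L=0$, it is essentially constant.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:holder} to $1+\min(1,d(z,g))$, for $z$ in a countable dense set. These functions have a common local modulus of continuity on a conull set, and so $g$ does too. If $L=0$, apply the proposition to $1+\mathbf 1_E\circ g$ for Borel sets $E$, and use that $U$ is connected.
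\end{proof}

\section{Finiteness}\label{sec:finite}
In this section we prove Theorem~\ref{thm:finite}. We assume throughout that $\cC^*$ contains infinitely many closed $\Gamma$-orbits.

Let $K\subset\CC$ be a finitely generated field, closed under complex conjugation, that contains the matrix entries of the preimage of $\Gamma$ in $\mathrm{SL}_2(\CC)$. Let $\sigma:K\to k$ be an embedding in a local field, where we take $k=\CC$ in the archimedean case. Put $V_k=M_2(k)$, with the form $-\det$, and
$$\rho_1(\gamma)=\sigma(\gamma),\qquad\rho_2(\gamma)=\sigma(\bar\gamma),\qquad\rho(\gamma)x=\rho_1(\gamma)\,x\,\rho_2(\gamma)^{\mathsf T}.$$
Here $\rho_1$ and $\rho_2$ take values in $\mathrm{PSL}_2(k)$. The group $\Gamma$ is Zariski dense in $\mathrm{SO}(V)$. So $\rho$ is absolutely irreducible, and neither $\rho_j$ preserves a nonempty finite subset of $\PP^1(\bar k)$.

\begin{thm}\label{thm:super}
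Either $\rho$ has bounded image, or $k=\CC$ and $\rho_1,\rho_2$ are conjugate, in some order, to $\gamma\mapsto\gamma$ and $\gamma\mapsto\bar\gamma$.
\end{thm}

\paragraph{Equivariant maps along pencils.}
We begin with four facts about a measurable equivariant map $\Phi$ from $\cC^*$ to a Polish $\Gamma$-space. Put $\Phi_\omega(t)=\Phi(v+t\xi)$. Then
\begin{equation}\label{eq:curve}
\Phi_{\Theta\omega}(|\xi_1|t)=s_1^{-1}\Phi_\omega(t).
\end{equation}
By Proposition~\ref{prop:lebesgue}, any almost sure property of paths holds almost surely for $\Theta^n\omega^t$, for Lebesgue-almost every $t$ and all large $n$. In particular $\Phi_\omega$ is defined almost everywhere on $\R$. It is approximately continuous at almost every $t$, and hence almost surely at $0$.

\smallskip\noindent
\textbf{(A)} \emph{If $\Phi_\omega$ is almost surely constant, then $\Gamma$ has a fixed point in the target.}

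By Corollary~\ref{cor:cont}, $\Phi$ is essentially constant on each translate of $U$, and so on the connected set $\cC^*$.

\smallskip\noindent
\textbf{(B)} \emph{If $I$ is a continuous invariant function of three points, then almost everywhere}
$$I(\Phi(v),\Phi_\omega(t),\Phi_\omega(t'))=I(\Phi(v),\Phi(v),\Phi(v)).$$

By \eqref{eq:curve} and Lemma~\ref{lm:scale}, the left side is unchanged when $(t,t')$ is replaced by $(rt,rt')$. Let $r\to0$. Together with (A), this shows that \emph{if the target has an invariant metric, then $\Gamma$ has a fixed point.}

\smallskip\noindent
\textbf{(C)} \emph{Suppose each $\Phi_\omega$ takes values in a projective (or affine) line over $k$, and $\Gamma$ acts between these lines by projective (or affine) maps. If $\Gamma$ has no fixed point, then $k=\CC$, and almost surely $\Phi_\omega$ is a nonconstant projective (or affine) function of $t$.}

By (A) and ergodicity, $\Phi_\omega$ is almost surely nonconstant. Let $G$ be the projective (or affine) group of the line. The $G$-orbits of measurable maps from $\R$ to the line form a countably separated space \cite[\S3.3]{Zim}. By Lemma~\ref{lm:scale}, the orbit of $\Phi_\omega$ is invariant under dilations about $0$. It is then invariant under dilations about almost every $t$, and so under all increasing affine maps $h$ of $\R$. If $\Phi_\omega$ took just two values, translations would preserve both level sets, which is impossible. Hence $\Phi_\omega\circ h=\chi(h)\Phi_\omega$ for a unique $\chi(h)\in G$. The homomorphism $\chi$ is Borel, so continuous, and it is nontrivial on translations. Thus $k=\CC$. Translations are commutators in a connected solvable group, so their images are unipotent. The curve $\Phi_\omega$ is an orbit of this unipotent one-parameter group, which proves (C).

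\smallskip\noindent
\textbf{(D)} \emph{In {\normalfont(C)}, let $w(\omega)$ be the derivative of $\Phi_\omega$ at $0$. For two independent walks from $v$, the vectors $w$ and $w'$ are almost surely linearly independent over $\CC$.}

Regard the two walks as a future and a past, with limits $\xi$ and $\eta$. Where $w$ and $w'$ are proportional, \eqref{eq:curve} shows that $r^2|\ip\xi\eta|\,|w/w'|$ descends to the space $Y$ in the proof of Lemma~\ref{lm:scale}. The flow $a_u$ multiplies this positive function by $e^{-2u}$. By Poincar\'e recurrence, its domain has measure zero.

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Assume that $\rho$ is unbounded.

\smallskip\noindent
\emph{Step 1: a map to measures.} If $\Gamma v$ is closed in $\cC^*$, then by Theorem~\ref{thm:MMO} the stabilizer $\Gamma^v$ is a nonelementary Fuchsian group. So $\CC v$ is the only $\Gamma^v$-invariant line in $V_\CC=M_2(\CC)$, and it is the fixed space of $\Gamma^v$. It is therefore defined over $K$, and has an image $[\sigma v]\in\PP(V_k)$ depending equivariantly on $v$.

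Let $\mu_i$ be the normalized counting measure on a union of $i$ closed orbits. Each orbit meets $U_0$, so the atoms have mass at most $1/i$. By Lemma~\ref{lm:energy}, the measures $\nu_i=\psi\Psi\mu_i$ satisfy
$$(\nu_i\times\nu_i)\{|\Delta|<\epsilon\}=O(\epsilon^\alpha+1/i).$$
So every weak limit of the $\mu_i$ is normalized and has no atoms. By Theorem~\ref{thm:measure} it is Haar measure. Lift $\mu_i$ to $\cC^*\times\PP(V_k)$ by $v\mapsto(v,[\sigma v])$, take a weak limit, and disintegrate it. We obtain an equivariant measurable map from $\cC^*$ to the probability measures on $\PP(V_k)$.

\smallskip\noindent
\emph{Step 2: reduction to points.} We use two facts from \cite[\S3.2]{Zim}. The $\mathrm{PGL}(V_k)$-orbits of probability measures on $\PP(V_k)$ form a countably separated space. A measure with noncompact stabilizer is supported on a union of two proper subspaces.

By ergodicity our map takes values in one orbit. If the stabilizer were compact, this orbit would have an invariant metric, and $\rho$ would be bounded by (B). So the measures charge proper subspaces. Among the charged subspaces of least dimension, take those of greatest mass. This gives an equivariant finite family of subspaces.

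Replace $k$ by the finite extension generated by the square roots of its elements. Replace hyperplanes by their orthogonal lines, and a family of several lines by the planes spanned by pairs of them. The null quadric in $\PP(V_k)$ is $\PP^1\times\PP^1$. A null line is a point of it, and a plane meets it in one point, two points or a ruling. So we obtain an equivariant choice of either one non-null line in $V_k$, or a nonempty finite subset of $\PP^1(k)$ for one of the $\rho_j$.

Subsets with at least three points have closed $\mathrm{PGL}_2(k)$-orbits and finite stabilizers, so they are excluded by (B). Single points are excluded by (C) and (D), since $\PP^1$ has dimension one. A pair of points is a non-null line in $\mathfrak{sl}_2(k)$. We are left with an equivariant map
$$\Phi:\cC^*\to\{x\in E:\ip xx=1\}/\pm1,\qquad E=V_k\ \text{ or }\ E=\mathfrak{sl}_2(k),$$
and $\Gamma$ has no fixed point in the target.

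\smallskip\noindent
\emph{Step 3: pencils go to null lines.} Let $x,y,z$ represent $\Phi(v),\Phi_\omega(t),\Phi_\omega(t')$. By (B),
$$\ip xy^2=\ip xz^2=1,\qquad\ip xy\ip yz\ip zx=1.$$
Choose signs so that $\ip xy=\ip xz=1$. Then $y-x$ and $z-x$ are orthogonal null vectors in $x^\perp$. This space is nondegenerate of dimension at most three, so they are proportional. Thus $\Phi_\omega$ lies in an affine line. By (C), $k=\CC$ and
$$\Phi_\omega(t)=\pm(x+t\,w(\omega)),$$
where $w(\omega)\in x^\perp$ is null and nonzero. If $\dim E=3$, then $x^\perp$ has only two null lines, contradicting (D). So $E=V_\CC$, and (D) gives $\ip w{w'}\ne0$ for independent walks.

The ratio $\ip w{w'}/\ip\xi\eta$ is a shift-invariant function of the two-sided path, so it is a constant $\kappa^2\ne0$. The limits of three independent walks from $v$ form a basis of $v^\perp$. Comparing inner products with this basis, we find a unique $g(v)\in\mathrm O(V_\CC)$ with
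$$g(v)v=x,\qquad\kappa\,g(v)\xi=w(\omega)\quad\text{for $\bP_v$-almost every }\omega.$$
Changing the sign of $x$ changes that of $g(v)$. So we have a measurable map $g:U\to\mathrm O(V_\CC)/\pm1$, and by uniqueness
\begin{equation}\label{eq:g}
g(s^{-1}v)=\rho(s)^{-1}g(v)\,s\qquad\text{for $s\in S$ and almost every }v\in U\cap sU.
\end{equation}
By ergodicity of the walk, $\det g$ is constant.

\smallskip\noindent
\emph{Step 4: $g$ is continuous.} For $m_0$-almost every $t$, put $h=g(v)^{-1}g(v+t\xi)$. The vector $w$ is constant along the pencil. So with the right choice of sign, $h\xi=\xi$ and $h(v+t\xi)=v+\kappa t\xi$. As $\det h=1$, it acts trivially on $\xi^\perp/\xi$. Therefore
$$h=\exp(\xi\wedge z_\omega(t))\quad\text{for a unique }z_\omega(t)\in(\xi^\perp/\R\xi)\otimes\CC,$$
where $(\xi\wedge z)y=\ip zy\xi-\ip\xi yz$. Let $n_\omega(t)$ be the Hermitian norm of $z_\omega(t)$. By \eqref{eq:g},
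$$n_{\Theta\omega}(|\xi_1|t)=|\xi_1|\,n_\omega(t).$$
This relation extends $n_\omega$ to almost all $t\in\R$. By Lemma~\ref{lm:scale}, the function $t\mapsto n_\omega(rt)/r$ is independent of $(\omega,r)$. It is then homogeneous of degree one, so $n_\omega(t)\le L|t|$ for a constant $L$. Thus $g$ is Lipschitz along pencils for a left-invariant Riemannian metric. By Corollary~\ref{cor:cont} we may take $g$ continuous, and then \eqref{eq:g} holds at every point of $U\cap sU$.

\smallskip\noindent
\emph{Step 5: translation lengths.} Let $1\ne\gamma\in\Gamma$. It acts by a rotation on the circle of planes containing its axis, and preserves the nonempty open subset lying in $\cC^*$. So some orbit $\{\gamma^nv\}$ is relatively compact in $\cC^*$. Carry out Steps 3 and 4 with $U_0$ containing the closure of this orbit, and with $\gamma\in S$. By \eqref{eq:g}, the sequence $\rho(\gamma)^{-n}g(v)\gamma^n$ stays in a compact subset of $\mathrm O(V_\CC)/\pm1$. Hence the eigenvalues of $\rho(\gamma)$ and of $\gamma$ on $V_\CC$ have the same moduli.

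Let $\tau_1,\tau_2,\tau$ be the translation lengths of $\rho_1(\gamma),\rho_2(\gamma),\gamma$. The two lists of moduli are $e^{(\pm\tau_1\pm\tau_2)/2}$ and $e^{\pm\tau},1,1$. So $\tau_1=\tau_2=\tau$. Nonelementary representations in $\mathrm{PSL}_2(\CC)$ with equal translation lengths are conjugate by an isometry of $\HH^3$ \cite{Kim}. Thus each $\rho_j$ is conjugate to $\gamma\mapsto\gamma$ or to $\gamma\mapsto\bar\gamma$. They are not conjugate to each other, because $\rho$ is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The first assertion follows from the second, so we keep the assumption that there are infinitely many closed orbits.

Let $\Gamma v$ be closed in $\cC^*$, and suppose it accumulates in $\cC$. Since $\Gamma v$ contains a basis of $V$, the numbers $\ip v{\gamma v}$ include an infinite bounded set $I$. They lie in the ring generated by $\frac12$, the entries of $v$ and of $\Gamma$, and their conjugates. An infinite subset of a finitely generated integral domain becomes unbounded under some embedding in a local field \cite[Lemma~2.1]{BG}. Choose such an embedding $\sigma$ for $I$, and let $K$ be the field of fractions.

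We have $\sigma\ip v{\gamma v}=\ip{\sigma v}{\rho(\gamma)\sigma v}$, so $\rho$ is unbounded. By Theorem~\ref{thm:super}, $k=\CC$ and $\rho(\gamma)=\pm A\gamma A^{-1}$ for an isometry $A$ of $V_\CC$. The unit vector $A^{-1}\sigma v$ spans a $\Gamma^v$-invariant line, so it equals $\pm v$. Thus $\sigma\ip v{\gamma v}=\pm\ip v{\gamma v}$, and $\sigma(I)$ is bounded. This contradiction shows that no plane is exotic.

Finally we prove arithmeticity. If some trace of $\Gamma$ were not an algebraic integer, it would have absolute value greater than one under a nonarchimedean embedding of $K$. Theorem~\ref{thm:super} excludes this. So the invariant trace field is a number field, and it is not real because $\Gamma$ preserves no circle. Consider an embedding of it other than the identity and complex conjugation. It extends to some $\sigma:K\to\CC$, and by Theorem~\ref{thm:super} the representation $\rho_1$ is bounded. So the embedding is real, and the invariant quaternion algebra is ramified there. The subgroup generated by squares in $\Gamma$ therefore spans an order whose norm one group is an arithmetic lattice \cite[\S\S8.2--8.3]{MR}. The normalizer of this lattice is an arithmetic lattice containing $\Gamma$.
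\end{proof}

\begin{thebibliography}{MMO2}

\bibitem[AB]{AB} P.~Abramenko and K.~S. Brown. \emph{Buildings: Theory and Applications}. Springer, 2008.

\bibitem[Bab]{Bab} M.~Babillot. On the mixing property for hyperbolic systems. \emph{Israel J. Math.} \textbf{129} (2002), 61--76.

\bibitem[BFMS]{BFMS} U.~Bader, D.~Fisher, N.~Miller, and M.~Stover. Arithmeticity, superrigidity, and totally geodesic submanifolds. \emph{Ann. of Math.} \textbf{193} (2021), 837--861.

\bibitem[BG]{BG} E.~Breuillard and T.~Gelander. A topological Tits alternative. \emph{Ann. of Math.} \textbf{166} (2007), 427--474.

\bibitem[Bro]{Bro} R.~Brooks. Circle packings and co-compact extensions of Kleinian groups. \emph{Invent. Math.} \textbf{86} (1986), 461--469.

\bibitem[DR]{DR} G.~De Philippis and F.~Rindler. On the structure of $\mathcal A$-free measures and applications. \emph{Ann. of Math.} \textbf{184} (2016), 1017--1039.

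\bibitem[DS]{DS} B.~Dular and J.-M. Schlenker. Convex co-compact hyperbolic manifolds are determined by their pleating lamination. arXiv:2403.10090.

\bibitem[EM]{EM} D.~B.~A. Epstein and A.~Marden. Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces. In \emph{Analytical and Geometric Aspects of Hyperbolic Space}. Cambridge University Press, 1987.

\bibitem[KS]{KS} L.~Keen and C.~Series. Continuity of convex hull boundaries. \emph{Pacific J. Math.} \textbf{168} (1995), 183--206.

\bibitem[Kim]{Kim} I.~Kim. Marked length rigidity of rank one symmetric spaces and their product. \emph{Topology} \textbf{40} (2001), 1295--1323.

\bibitem[Led]{Led} F.~Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186. Springer, 1986.

\bibitem[LZ]{LZ} Y.~Luo and Y.~Zhang. Disk patterns, quasi-duality and the uniform bounded diameter conjecture. arXiv:2408.10344.

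\bibitem[MR]{MR} C.~Maclachlan and A.~W. Reid. \emph{The Arithmetic of Hyperbolic 3-Manifolds}. Springer, 2003.

\bibitem[MM]{MM} G.~Margulis and A.~Mohammadi. Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces. \emph{Ergodic Theory Dynam. Systems} \textbf{42} (2022), 1188--1219.

\bibitem[MMO1]{MMO1} C.~T. McMullen, A.~Mohammadi, and H.~Oh. Geodesic planes in hyperbolic 3-manifolds. \emph{Invent. Math.} \textbf{209} (2017), 425--461.

\bibitem[MMO2]{MMO2} C.~T. McMullen, A.~Mohammadi, and H.~Oh. Geodesic planes in the convex core of an acylindrical 3-manifold. \emph{Duke Math. J.} \textbf{171} (2022), 1029--1060.

\bibitem[Mil]{Mil} N.~Miller. Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds. arXiv:2610.23594.

\bibitem[MO]{MO} A.~Mohammadi and H.~Oh. Isolations of geodesic planes in the frame bundle of a hyperbolic 3-manifold. \emph{Compos. Math.} \textbf{159} (2023), 488--529.

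\bibitem[Rat]{Rat} M.~Ratner. Raghunathan's topological conjecture and distributions of unipotent flows. \emph{Duke Math. J.} \textbf{63} (1991), 235--280.

\bibitem[Sha]{Sha} N.~Shah. Closures of totally geodesic immersions in manifolds of constant negative curvature. In \emph{Group Theory from a Geometrical Viewpoint}, pages 718--732. World Scientific, 1991.

\bibitem[TZ]{TZ} T.~Torkaman and Y.~Zhang. Geodesic planes in a geometrically finite end and the halo of a measured lamination. arXiv:2210.03937.

\bibitem[Zha]{Zha} Y.~Zhang. Existence of an exotic plane in an acylindrical 3-manifold. arXiv:2101.08956.

\bibitem[Zim]{Zim} R.~J. Zimmer. \emph{Ergodic Theory and Semisimple Groups}. Birkh\"auser, 1984.

\end{thebibliography}
\end{document}
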